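\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Galt}{G_{alt}}
\newcommand{\rank}{\operatorname{rank}}

\title{Lower Bounds for Steiner Shortcut Sets and Hopsets via Random Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove lower bounds for shortcut sets and exact hopsets that may use Steiner vertices. These structures reduce the number of hops between the vertices of a graph while preserving reachability or distances. Steiner vertices defeat the standard lower bound constructions, and the previous lower bound allowing them is about $n^{1/56}$, due to Bernstein, Fleischmann, Haeupler, Hoppenworth and Saranurak. For $O(n)$-sized Steiner shortcut sets we prove a diameter lower bound of $\tilde\Omega(n^{1/4})$, which is the best bound known even without Steiner vertices. For Steiner exact hopsets with $p\ge n$ edges we show that the optimal hopbound is $\tilde\Theta(n/\sqrt p)$, so Steiner vertices do not improve on folklore sampling. For $O(m)$-sized sets we obtain $n^{1/4-o(1)}$ and $n^{1/2-o(1)}$, respectively, provided that paths have $o(\log^{1/3}n)$ consecutive Steiner vertices.

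The proofs show that short routes reveal many bits of a random $2$-lift of the graph. The $O(m)$ bounds also use a new alternation product whose number of coordinates does not grow with its number of factors.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many parallel, distributed and streaming algorithms for reachability and shortest paths are fast when the relevant paths have few edges. It is therefore common to augment the input graph first, so that such paths exist. The basic extremal question is how few hops can be guaranteed by an augmentation of a given size. Throughout, $n$ and $m$ are the numbers of vertices and edges of the input graph.

\paragraph{Shortcut Sets and Hopsets.}
A \emph{shortcut set} for a directed graph is a set of new edges that leaves reachability unchanged \cite{Tho92}. Its \emph{diameter} is the largest finite distance after the edges are added. An \emph{exact hopset} for a weighted graph is a set of new weighted edges that leaves distances unchanged. Its \emph{hopbound} is the least $\beta$ such that every connected pair has a shortest path with at most $\beta$ edges.

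The folklore construction, attributed to Ullman and Yannakakis \cite{UY91}, joins all pairs in a random sample of vertices. It gives an exact hopset with $p$ edges and hopbound $O((n/\sqrt p)\log n)$. Bodwin and Hoppenworth \cite{BH23} showed that this is nearly optimal. For shortcut sets of near-linear size, Kogan and Parter \cite{KP22a} achieved diameter $\tilde O(n^{1/3})$, and the best lower bound is $\tilde\Omega(n^{1/4})$ \cite{BH23}. With $O(m)$ shortcuts, the exponent of the lower bound was raised from $1/17$ \cite{Hes03} to $1/11$ \cite{HP21}, to $1/8$ by Lu, Vassilevska Williams, Wein and Xu \cite{LVWX22}, and then to $1/5$ \cite{VXX24} and $2/9$ \cite{HXX25}.

\paragraph{Steiner Vertices.}
An algorithm is free to add vertices as well as edges. A \emph{Steiner shortcut set} for $G=(V,E)$ is a set $E_+$ of edges on $V\cup V_+$ such that $(V\cup V_+,E\cup E_+)$ has the same reachability relation on $V$ as $G$. A \emph{Steiner exact hopset} is defined likewise, with nonnegative real weights and with distances in place of reachability. The size is $|E_+|$, and diameter and hopbound are measured over pairs in $V$. The \emph{thickness} is the largest number of edges on a path between two vertices of $V$ whose inner vertices all lie in $V_+$. Ordinary shortcut sets and hopsets have thickness $1$.

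Bernstein et al.\ \cite{BFP25} showed that the earlier lower bound constructions break down when Steiner vertices are allowed. They recovered a polynomial lower bound for thickness $o(\log n/\log\log n)$. Bernstein, Fleischmann, Haeupler, Hoppenworth and Saranurak \cite{BFH26} then removed the thickness restriction. They proved that $O(m^{1+\epsilon})$ edges can leave diameter, or hopbound, $n^{1/56-O(\epsilon)}$, and they report a claimed optimization to $n^{1/26}$. They ask whether Steiner shortcuts can beat the $n^{2/9}$ lower bound for ordinary shortcuts. We show that they cannot when the size is near-linear in $n$, or when it is near-linear in $m$ and the thickness is small. See Table~\ref{tab:bounds}.

\begin{table}[t]
\centering
{\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{Citation} & \textbf{Size} & \textbf{Thickness} & \textbf{Diameter} & \textbf{Hopbound}\\ \hline
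\cite{UY91,KP22a} & $\tilde O(n)$ & $1$ & $\tilde O(n^{1/3})$ & $\tilde O(n^{1/2})$\\ \hline\hline
\cite{BH23} & $O(n)$ & $1$ & $\tilde\Omega(n^{1/4})$ & $\tilde\Omega(n^{1/2})$\\ \hline
\cite{LVWX22} & $O(m)$ & $1$ & $\Omega(n^{1/8})$ & \\ \hline
\cite{HXX25} & $O(m)$ & $1$ & $\Omega(n^{2/9})$ & $\Omega(n^{2/7})$\\ \hline
\cite{BFH26} & $O(m^{1+\epsilon})$ & any & $n^{1/56-O(\epsilon)}$ & $n^{1/56-O(\epsilon)}$\\ \hline
\textbf{New} & $\tilde O(n)$ & any & $\tilde\Omega(n^{1/4})$ & $\tilde\Omega(n^{1/2})$\\ \hline
\textbf{New} & $\tilde O(m)$ & $o(\log^{1/3}n)$ & $n^{1/4-o(1)}$ & $n^{1/2-o(1)}$\\ \hline
\end{tabular}}
\caption{Shortcut sets and exact hopsets. The first row gives upper bounds and the others give lower bounds. The hopset bounds of \cite{HXX25,BFH26} hold even for unweighted graphs.}
\label{tab:bounds}
\end{table}

\paragraph{Lower Bound Constructions.}
Lower bounds in this area use many long \emph{critical paths}, each the only path (or the only shortest path) between its endpoints. An ordinary shortcut helps a critical path only if both of its ends lie on that path. A Steiner vertex has no such location. The method of \cite{BFH26} gives it one, by forcing all critical paths that could share a Steiner vertex to share an original vertex. This takes many extra coordinates, which lower the exponent.

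We do not locate the Steiner vertices. We count the information that they must store. Counting arguments appear in \cite{AB17,ABP18}, and Bodwin and Samborska \cite{BS26} use the fact that a shortcut certifies the subpath it bypasses. Those arguments give each critical path edges of its own. For edge-disjoint critical paths, the best known exponents at linear size are $1/6$ for shortcut sets \cite{HP21} and $1/3$ for hopsets \cite{KP22b}. Our argument works with heavily overlapping paths.

\subsection{Results}

Our first two theorems place no restriction on the Steiner vertices.

\begin{theorem}[Steiner shortcut lower bound]\label{thm:shortcut}
For all $n\le p\le n^2$, there is a directed acyclic graph with $n$ vertices and $O(p\log^2n)$ edges on which every Steiner shortcut set of size at most $p$ has diameter
\[\Omega\!\left(\frac{n}{p^{3/4}\log^{5/4}n}\right).\]
\end{theorem}

For $p=\tilde O(n)$ this is $\tilde\Omega(n^{1/4})$.

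\begin{theorem}[Steiner hopset lower bound]\label{thm:hopset}
For all $n\le p\le n^2$, there is an undirected graph with $n$ vertices, $O(p\log^2n)$ edges and positive integer weights at most $n^{O(1)}$ on which every Steiner exact hopset of size at most $p$ has hopbound
\[\Omega\!\left(\frac{n}{\sqrt p\,\log n}\right).\]
\end{theorem}

The folklore construction matches Theorem~\ref{thm:hopset} within a factor of $O(\log^2n)$ throughout this range. The next theorem allows the augmentation to be larger than the graph.

\begin{theorem}[Lower bounds for size $O(m)$]\label{thm:Om}
For all integers $n\ge2$ and $K,t\ge1$, there is a number $Z=(2^tK\log n)^{O(t^2)}$ such that the following hold.
\begin{enumerate}
\item There is an $n$-vertex directed acyclic graph on which every Steiner shortcut set of size at most $Km$ and thickness at most $t$ has diameter at least $n^{1/4}/Z$.
\item There is an $n$-vertex weighted undirected graph on which every Steiner exact hopset of size at most $Km$ and thickness at most $t$ has hopbound at least $n^{1/2}/Z$.
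\end{enumerate}
\end{theorem}

We have $Z=n^{o(1)}$ if $K$ is polylogarithmic and $t=o(\log^{1/3}n)$, and also if $K=n^{o(1)}$ and $t$ is constant. The case $t=1$ gives $\tilde\Omega(n^{1/4})$ for the $O(m)$ shortcut problem of \cite{LVWX22,VXX24,HXX25}. We do not settle the case of $m^{1+o(1)}$ edges and unrestricted thickness, nor the exact exponent for shortcut sets.

The theorems rest on two constructions. A \emph{template} is a layered directed graph with integer edge costs, together with a set $\Pi$ of critical paths from the first layer to the last. Each critical path must be the unique cheapest path between its endpoints. The template has \emph{range} $J$ if every path from the first layer to the last has cost in $[0,J)$. For an integer $i\ge1$, the \emph{level} $\ell_i$ is the largest power of $2$ dividing $i$.

\begin{theorem}[Properties of $G_0$]\label{thm:G0}
For integers $Q\ge1$ and $h\ge2$, and $D=2^h$, there is a template $G_0$ with layers $0,\dots,D$ and the following properties.
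\begin{enumerate}
\item It has $(D+1)QDh$ vertices, $|\Pi|=Q^2D^2h$ critical paths, at most $h|\Pi|$ edges, and range $Q^2D^2h$. Edge costs have absolute value $O(Q^2D^2)$.
\item An edge entering layer $i$ lies on at most $D/\ell_i$ critical paths.
\end{enumerate}
\end{theorem}

\begin{theorem}[Properties of $\Galt$]\label{thm:Galt}
For integers $B,j,h\ge2$, with $Q=B^j$ and $D=2^h$, there is a template $\Galt$ consisting of consecutive \emph{steps} $1,\dots,D$, each with $2j+2$ layers of edges. It has the following properties.
\begin{enumerate}
\item It has at most $2^{O(j)}QD^2h^2$ vertices, at most $2^{O(j)}h|\Pi|/B^{j-1}$ edges, and range $17Q^2D^2h$. Edge costs have absolute value $O(Q^2D^2)$.
\item Some edges are designated \emph{guess edges}, and each critical path uses exactly $j$ of them in each step.
\item A guess edge of step $i$ lies on at most $B^{j-1}D/\ell_i$ critical paths. Two distinct guess edges of step $i$ lie together on at most $B^{j-2}D/\ell_i$ critical paths.
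\end{enumerate}
\end{theorem}

\subsection{Organization}
Section~\ref{sec:overview} outlines the ideas. Section~\ref{sec:prelim} converts templates into graphs and proves two lemmas about lifts. Section~\ref{sec:construction} constructs $G_0$ and $\Galt$. Theorems~\ref{thm:shortcut} and~\ref{thm:hopset} are proved in Section~\ref{sec:On}, and Theorem~\ref{thm:Om} in Section~\ref{sec:Om}. Section~\ref{sec:conclusion} discusses the limits of the method.

\section{Technical Overview}\label{sec:overview}

\paragraph{Random Lifts.}
Make two copies of every vertex and assign a random bit to every edge. The bit decides whether the edge switches copies. If a subpath is the only way from $u$ to $v$, then the sum of its bits determines which copy of $v$ is reachable from a given copy of $u$. An augmentation that bypasses the subpath therefore reveals this sum, whatever Steiner vertices it uses. An augmentation with $p$ edges has a description of $O(p\log n)$ bits, so it can reveal only $O(p\log n)$ linearly independent sums.

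\paragraph{The Base Graph $G_0$.}
We must show that many of the bypassed subpaths are independent over $\F$, although the augmentation chooses them. As in \cite{BH23}, we let a subpath of length $\ell$ be shared by about $D/\ell$ critical paths. We arrange this by giving layer $i$ a degree proportional to $\ell_i$. Every subpath then has a single edge of highest level, and this edge alone bounds the number of critical paths sharing the subpath. Subpaths with different highest edges are independent by a triangular argument.

\paragraph{The Alternation Product $\Galt$.}
For Theorem~\ref{thm:Om} we need many more critical paths than edges. Alternation products \cite{Hes03,AB17,HP21,LVWX22} achieve this by splitting a move into parts, so that one edge reveals only one part. The product of \cite{LVWX22} spends one more coordinate for each additional part. We instead alternate between the $j$ base-$B$ digits of a single coordinate, in the manner of a butterfly network. The cost of a move is quadratic, and it has cross terms that no single edge can see. To handle them, a path first guesses the digitwise sum of its old and new positions. The edge costs add up to the intended quadratic if the guess is right, and to something larger otherwise.

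\paragraph{Sampling the Augmentation.}
An augmentation with $Km$ edges can store all the random bits, so counting alone says nothing. We use cell sampling, a technique from data structure lower bounds \cite{PTW10,Lar12}. If each bypass has at most $t$ edges and $j=t+1$, then a small sample of the augmentation still reveals more independent sums than it can store.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $[k]=\{0,\dots,k-1\}$. For $D=2^h$ with $h\ge2$,
\begin{equation}\label{eq:sum}
\sum_{i=1}^D\ell_i=\frac{Dh}{2}+D\le Dh.
\end{equation}
An integer at distance between $1$ and $\ell_i-1$ from $i$ has level less than $\ell_i$. A positive integer at distance exactly $\ell_i$ has level greater than $\ell_i$. This gives the following.

\begin{claim}\label{claim:ruler}
A nonempty interval in $\{1,\dots,D\}$ has a unique element $i$ of maximum level, and it is contained in $(i-\ell_i,i+\ell_i)$. No positive integer in $[i-\ell_i,i+\ell_i]$ other than $i$ has level $\ell_i$.
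\end{claim}

\subsection{From Templates to Graphs}

A template of range $J$ gives two graphs with critical paths.

\begin{itemize}
\item[--] \textbf{Reachability Version}: The vertices are pairs $(v,c)$, where $v$ is a template vertex and $c\in\Z/J\Z$. A template edge $v\to v'$ of cost $c'$ gives the edges $(v,c)\to(v',c+c')$. Each critical path gives $J$ critical paths, one for each initial $c$.

Each of these is the only path between its endpoints. Indeed, a competing path projects to a template path with the same endpoints and the same cost modulo $J$. Both costs lie in $[0,J)$, so they are equal, and the paths coincide.

\item[--] \textbf{Weighted Version}: Suppose there are $T$ layers of edges and all edge costs have absolute value at most $c_{\max}$. Forget the directions, and add $\Gamma=(T+2)c_{\max}+1$ to every cost to obtain a positive weight.

A walk from the first layer to the last that ever moves backward has weight at least $(T+2)(\Gamma-c_{\max})>T(\Gamma+c_{\max})$. Hence each critical path is the only shortest path between its endpoints.
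\end{itemize}

The reachability version multiplies the numbers of vertices, edges and critical paths by $J$. Both versions retain the template's upper bounds on the number of critical paths through an edge or a pair of edges.

A \emph{segment} is a subpath of a critical path with at least one edge. It is also the only path, or the only shortest path, between its endpoints.

\subsection{Random Lifts}

Let $G=(V,E)$ be either version of a template, and let $n\ge2|V|$. In the weighted case we assume that every critical path has weight at most $n^c$, where $c$ is an absolute constant. This holds in all our applications, since $Q,D\le n$.

For $x\in\F^E$, the \emph{lift} $G^x$ has vertex set $V\times\F$, padded with isolated vertices to size $n$. Each edge $e$ from $u$ to $v$ gives an edge of the same weight from $(u,b)$ to $(v,b+x_e)$, for both $b\in\F$. For a segment $\sigma$, write $x(\sigma)=\sum_{e\in\sigma}x_e$. An \emph{augmentation} of $G^x$ means a Steiner shortcut set in the reachability case and a Steiner exact hopset in the weighted case. Its \emph{hop count} is its diameter or hopbound, respectively.

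A subset $H$ of an augmentation \emph{spans} a segment $\sigma$ if $H$ contains a path from a copy of the first vertex of $\sigma$ to a copy of its last vertex. In the weighted case, this path must also have fewer than $n$ edges and have the same weight $w(\sigma)$ as $\sigma$. Let $\rank(H)$ be the rank over $\F$ of the edge incidence vectors of the segments spanned by $H$.

\begin{lemma}\label{lem:lift}
There is an absolute constant $C_0\ge1$ such that, with $L=C_0\log n$, some $x\in\F^E$ has the following property. Every subset $H$ of every augmentation of $G^x$ satisfies $\rank(H)\le L|H|$.
\end{lemma}

\begin{proof}
Since $\rank(H)\le|E|\le n^2$, it suffices to consider sizes $k=|H|$ with $1\le k\le n^2$. Name the Steiner vertices of $H$ by numbers in $[2k]$. The \emph{description} of $H$ is its list of edges. In the weighted case, we first discard edges of weight above $n^c$ and round the other weights up to multiples of $1/n$. For each $k$, the descriptions belong to a set of size at most $n^{c_1k}$ that does not depend on $x$, where $c_1$ is an absolute constant.

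A description determines a system of linear equations in $x$. For each segment $\sigma$ from $u$ to $v$ and each $b,b'\in\F$, include the equation
\[x(\sigma)=b+b'\]
if the description has a path from $(u,b)$ to $(v,b')$. In the weighted case, require that path to have weight less than $w(\sigma)+1$. Rounding adds less than $1$ to a path with fewer than $n$ edges. Thus every segment spanned by $H$ contributes an equation.

If $H$ belongs to an augmentation of $G^x$, then $x$ satisfies this system. In the reachability case, $G^x$ must have a path from $(u,b)$ to $(v,b')$. In the weighted case, it must have one of weight less than $w(\sigma)+1$, hence at most $w(\sigma)$ by integrality. In both cases the path projects onto $\sigma$, so $x(\sigma)=b+b'$.

A uniformly random $x$ satisfies a fixed system of rank $r$ with probability at most $2^{-r}$. Take $C_0=c_1+2$. The probability that, for some $k$, the vector $x$ satisfies the system of a description with rank above $Lk$ is at most
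\[\sum_{k\ge1}n^{c_1k}\,n^{-C_0k}=\sum_{k\ge1}n^{-2k}<1.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:pieces}
Let $E_+$ be an augmentation of $G^x$ with hop count at most $b<n$. Every critical path of $G$ can be cut into at most $b$ segments, called \emph{pieces}, each of which is a single edge or is spanned by $E_+$. If $E_+$ has thickness at most $t$, then every piece with more than one edge is spanned by a set of at most $t$ edges of $E_+$.
\end{lemma}

\begin{proof}
Lift the critical path to a path $\pi$ in $G^x$. It is the only path, or the only shortest path, between its endpoints. Take a simple path with at most $b$ edges between these endpoints in the augmented graph, choosing a shortest path in the weighted case. The augmentation preserves reachability or distances. Therefore the vertices of $G^x$ on this route lie on $\pi$, in the same order.

Cut $\pi$ at these vertices and project to $G$. Between two consecutive cuts, the route is either an edge of $G^x$ or a path in $E_+$ whose inner vertices are Steiner vertices. In the first case the piece is that edge, by uniqueness. In the second case the path spans the piece, and it has at most $t$ edges if the thickness is at most $t$.
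\end{proof}

\section{The Base Graph and the Alternation Product}\label{sec:construction}

Both templates use positions modulo an integer $M$. Moving by $a\in\Z$ in step $i$ has the intended cost
\[c_i(a)=\frac{D}{\ell_i}\,a(a+1)\ \ge\ 0.\]
A critical path is specified by a starting position and a \emph{label} $z\in[QD]$. In step $i$ it moves by
\[a_i(z)=\lfloor z\ell_i/D\rfloor\in[Q\ell_i].\]
Each element of $[Q\ell_i]$ equals $a_i(z)$ for exactly $D/\ell_i$ labels. Since $a_D(z)=z$, different labels give different paths. As usual \cite{Hes03}, uniqueness comes from convexity.

\begin{claim}\label{claim:convex}
If integers $a_1,\dots,a_D$ satisfy $\sum_i a_i=\sum_i a_i(z)$, then $\sum_i c_i(a_i)\ge\sum_i c_i(a_i(z))$. Equality holds only if $a_i=a_i(z)$ for all $i$.
\end{claim}

\begin{proof}
Let $g_i(a)=c_i(a)-(2z+1)a$. Then $g_i(a)-g_i(a-1)=2aD/\ell_i-2z-1$. This is negative for $a\le a_i(z)$ and positive for $a>a_i(z)$. So $a_i(z)$ is the unique integer minimizer of $g_i$. Sum over $i$.
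\end{proof}

\subsection{The Base Graph $G_0$}

\paragraph{Construction of $G_0$.} Let $M=QDh$.
\begin{itemize}
\item[--] \textbf{Vertex Set}: The pairs $(i,u)$ with $0\le i\le D$ and $u\in\Z/M\Z$.
\item[--] \textbf{Edge Set}: For each $1\le i\le D$, each $u$, and each $a\in[Q\ell_i]$, an edge $(i-1,u)\to(i,u+a)$ of cost $c_i(a)$.
\item[--] \textbf{Critical Paths}: For each $u$ and each $z\in[QD]$, the path from $(0,u)$ with moves $a_1(z),\dots,a_D(z)$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:G0}]
There are $(D+1)M$ vertices and $MQD$ critical paths. By \eqref{eq:sum}, there are $MQ\sum_i\ell_i\le h|\Pi|$ edges. An edge entering layer $i$ has nonnegative cost less than $Q^2D\ell_i$, which gives the bounds on costs and range.

The moves of a path from layer $0$ to layer $D$ sum to an integer in $[0,M)$. Two such paths with the same endpoints therefore have the same sum in $\Z$. By Claim~\ref{claim:convex}, each critical path is the unique cheapest one.

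Finally, an edge entering layer $i$ determines $a_i(z)$, leaving $D/\ell_i$ labels. The edge and the label determine the critical path.
\end{proof}

\subsection{The Alternation Product Graph $\Galt$}

\paragraph{Construction of $\Galt$.}
Let $Q=B^j$ and $M=2QDh$. The \emph{main vertices} are the pairs $(i,u)$ with $0\le i\le D$ and $u\in\Z/M\Z$. Step $i$ is a network from the main vertices $(i-1,\cdot)$ to the main vertices $(i,\cdot)$. A route through it goes from a position $QU+\alpha$ to a position $Q(U+A)+\beta$, where
\[U\in\Z/(M/Q)\Z,\qquad A\in\{0,\dots,\ell_i\},\qquad \alpha,\beta\in[Q].\]
Its move is $a=QA+\beta-\alpha$. Write $\alpha=\sum_{r\in[j]}\alpha_rB^r$ and $\beta=\sum_{r\in[j]}\beta_rB^r$ in base $B$. The route makes a guess $\gamma_r\in[2B-1]$ for each sum $\alpha_r+\beta_r$. Put
\[\gamma_{\ge r}=\sum_{k\ge r}\gamma_kB^k,\qquad \gamma=\gamma_{\ge0},\qquad \gamma_{<r}=\gamma-\gamma_{\ge r}.\]

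\begin{itemize}
\item[--] \textbf{Vertex Set}: Step $i$ has inner layers $0,\dots,2j$. A vertex of an inner layer is a tuple $(U,A,\rho,y)$, where $\rho\in(\Z/16\Z)^j$. For $0\le k\le j$, the vector $y$ ranges over all vectors of the form
\begin{align*}
&(\alpha_0,\dots,\alpha_{j-k-1},\gamma_{j-k},\dots,\gamma_{j-1}) &&\text{in inner layer }k,\\
&(\beta_0,\dots,\beta_{k-1},\gamma_k,\dots,\gamma_{j-1}) &&\text{in inner layer }j+k.
\end{align*}

\item[--] \textbf{Edge Set}: There are four kinds of edges. Those between inner layers preserve $U$, $A$ and $\rho$. Every cost below is multiplied by $D/\ell_i$.
\begin{enumerate}
\item For each $A$, an \emph{entry edge} goes from $(i-1,QU+\alpha)$ to $(U,A,\rho,(\alpha_0,\dots,\alpha_{j-1}))$ in inner layer $0$, where $\rho_r=\alpha_r\bmod16$. It costs $QA(QA+1)-(2QA+1)\alpha+2\alpha^2$.
\item For $r=j-1,\dots,0$ in turn, a \emph{guess edge} replaces $\alpha_r$ by any $\gamma_r\in[2B-1]$. It costs $-2B^r\alpha_r\gamma_{\ge r}$.
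\item For $r=0,\dots,j-1$ in turn, a \emph{write edge} replaces $\gamma_r$ by any $\beta_r\in[B]$ with $\rho_r+\beta_r\equiv\gamma_r\pmod{16}$. It costs $-2B^r\beta_r\gamma_{\ge r}$. For $r=0$ we add $2\sum_kB^k\gamma_k\gamma_{\ge k}-\gamma^2$ to this cost.
\item An \emph{exit edge} goes from $(U,A,\rho,(\beta_0,\dots,\beta_{j-1}))$ in inner layer $2j$ to $(i,Q(U+A)+\beta)$. It costs $(2QA+1)\beta+2\beta^2$.
\end{enumerate}
Each cost depends only on the endpoints of its edge.

\item[--] \textbf{Critical Paths}: There is one for each starting vertex $(0,u)$ and each $z\in[QD]$. In step $i$, it chooses $A$ and $\beta$ so that $\alpha+a_i(z)=QA+\beta$, and it guesses $\gamma_r=\alpha_r+\beta_r$ for every $r$.
\end{itemize}

\paragraph{Properties of $\Galt$.}
The main point is that a wrong guess always costs more.

\begin{claim}\label{claim:guess}
A route through step $i$ with move $a$ costs $c_i(a)+(D/\ell_i)X$, where $0\le X\le12Q^2$. Moreover, $X=0$ if and only if $\gamma_r=\alpha_r+\beta_r$ for all $r$.
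\end{claim}

\begin{proof}
Let $\delta_r=\alpha_r+\beta_r-\gamma_r$ and $\delta=\sum_r\delta_rB^r$, so that $\alpha+\beta=\gamma+\delta$. Omit the factor $D/\ell_i$. The entry and exit edges together cost $a(a+1)+(\alpha+\beta)^2$. The other edges together cost $-\gamma^2-2\sum_rB^r\delta_r\gamma_{\ge r}$. Hence
\[X=(\gamma+\delta)^2-\gamma^2-2\sum_rB^r\delta_r\gamma_{\ge r}
=\delta^2+2\sum_rB^r\delta_r\gamma_{<r}.\]
Both $|\delta_k|$ and $\gamma_k$ are at most $2B-2$. So for $0\le r\le j$,
\[\sum_{k<r}B^k|\delta_k|<2B^r\qquad\text{and}\qquad 0\le\gamma_{<r}<2B^r.\]
Taking $r=j$ gives $X\le4Q^2+8Q^2$.

If all $\delta_r$ vanish, then $X=0$. Otherwise let $r$ be the largest index with $\delta_r\ne0$, and let $d=|\delta_r|$. The write edges force $\delta_r\equiv0\pmod{16}$, so $d\ge16$. We have $|\delta|\ge(d-2)B^r$ and $\sum_kB^k|\delta_k|\le(d+2)B^r$. Therefore
\[X\ge B^{2r}\big((d-2)^2-4(d+2)\big)>0.\qedhere\]
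\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Galt}]
A move in step $i$ lies in $(-Q,Q\ell_i+Q)$. So the sum of all $D$ moves lies in a fixed open interval of length $Q\sum_i(\ell_i+2)\le M$. Paths with the same first and last main vertices thus have the same sum in $\Z$. By Claims~\ref{claim:convex} and~\ref{claim:guess}, a path that joins the endpoints of a critical path at no greater cost makes the same moves and always guesses correctly. It is therefore the critical path.

By Claim~\ref{claim:guess}, a route through step $i$ has cost between $0$ and $(D/\ell_i)(4Q^2\ell_i^2+12Q^2)\le16Q^2D\ell_i$. With \eqref{eq:sum}, this gives the range. Each edge cost has absolute value $O(Q^2D\ell_i)$.

An inner layer of step $i$ has at most $(M/Q)(\ell_i+1)16^j(2B)^j\le2\cdot32^jM\ell_i$ vertices, each of out-degree at most $2B$. The step has $M(\ell_i+1)$ entry edges. By \eqref{eq:sum}, there are at most $2^{O(j)}MDh$ vertices and $2^{O(j)}BMDh$ edges in total. Since $|\Pi|=MB^jD$, this proves item 1. Item 2 holds by construction.

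For item 3, a guess edge for digit $r$ reveals $U$, $A$, the digits $\alpha_k$ with $k\le r$, and the guesses $\gamma_k$ with $k\ge r$. On a critical path, $\gamma_k=\alpha_k+\beta_k$. The route through the step is thus determined by $j-1$ further digits, namely $\beta_k$ for $k<r$ and $\alpha_k$ for $k>r$. The route leaves at most $D/\ell_i$ labels, and the route and label determine the path.

Two distinct guess edges for the same digit never lie on one path. Guess edges for digits $r<r'$ leave only $\beta_k$ for $k<r$ and $\alpha_k$ for $k>r'$ undetermined. These are at most $j-2$ digits.
\end{proof}

\section{Application to Steiner Shortcut Sets and Hopsets}\label{sec:On}

We now prove Theorems~\ref{thm:shortcut} and~\ref{thm:hopset}. Let $G$ be either version of $G_0$, and let $P$ be its number of critical paths.

\begin{lemma}\label{lem:rank}
For every $x$, every augmentation $E_+$ of $G^x$ with hop count at most $D/2$ has $\rank(E_+)\ge P/4$.
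\end{lemma}

\begin{proof}
Cut the critical paths into pieces by Lemma~\ref{lem:pieces}. Each path has $D$ edges and at most $D/2$ pieces. So the spanned pieces, counted over all paths, have total length at least $PD/2$.

Give level $\ell_i$ to the edges entering layer $i$. By Claim~\ref{claim:ruler}, each piece has a unique edge of maximum level, which we call its \emph{top edge}. An edge of level $\ell$ lies on at most $D/\ell$ critical paths. On each of them it is the top edge of at most one piece, and that piece has length less than $2\ell$. The pieces with a given top edge therefore have total length at most $2D$. Hence at least $P/4$ distinct edges are top edges of spanned pieces.

Choose one spanned piece for each such edge. In any nonempty subfamily, consider a piece whose top edge $e$ has the largest level. If $e$ belonged to another piece of the subfamily, it would be the top edge of that piece too. So $e$ occurs exactly once, and the subfamily has nonzero sum. The chosen pieces are thus linearly independent.
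\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:shortcut} and~\ref{thm:hopset}]
Let $Q=\lceil600Lp/n\rceil=\Theta((p/n)\log n)$. Before padding, the lift has $n'$ vertices, where
\begin{align*}
n'&=2(D+1)Q^3D^3h^2, & P&=Q^4D^4h^2 &&\text{in the reachability version},\\
n'&=2(D+1)QDh, & P&=Q^2D^2h &&\text{in the weighted version}.
\end{align*}
In both cases $Qn'/4\le P\le Qn'/2$. Take the largest $h\ge2$ for which $n'\le n$. If there is none, the claimed lower bound is $O(1)$, and a graph with one edge suffices. Increasing $h$ by one multiplies $n'$ by at most $36$. So $n'\ge n/36$ and
\[P\ge Qn/144>4Lp.\]

Choose $x$ by Lemma~\ref{lem:lift}. An augmentation of $G^x$ of size at most $p$ has rank at most $Lp<P/4$. By Lemma~\ref{lem:rank}, its hop count exceeds $D/2$. Since $h\le\log n$, the reachability and weighted versions give, respectively,
\[D=\Omega\!\left(\Big(\frac{n}{Q^3\log^2n}\Big)^{1/4}\right)=\Omega\!\left(\frac{n}{p^{3/4}\log^{5/4}n}\right),
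\qquad
D=\Omega\!\left(\Big(\frac{n}{Q\log n}\Big)^{1/2}\right)=\Omega\!\left(\frac{n}{\sqrt p\,\log n}\right).\]
The lift has at most $2hP\le Qnh=O(p\log^2n)$ edges.
\end{proof}

\section{Application to Sets of Size $O(m)$}\label{sec:Om}

In this section we prove Theorem~\ref{thm:Om}. Set $j=t+1$. Let $G$ be either version of $\Galt$, with $P$ critical paths, and choose $x$ by Lemma~\ref{lem:lift}. We will choose $h$ last, so that $G^x$ has $n$ vertices after padding. In particular $h\le\log n$.

By Theorem~\ref{thm:Galt}, there is a number $\kappa=2^{O(j)}K\log^2n\ge1$, independent of $B$ and $h$, such that the number $m$ of edges of $G^x$ satisfies
\begin{equation}\label{eq:kappa}
Km\le\kappa\cdot\frac{P}{4(h+1)B^{j-1}}.
\end{equation}
We use the parameters
\[\Lambda=20jtL,\qquad q=\frac{1}{20j\kappa L},\qquad \theta=\frac{q^t}{4\kappa t},\qquad
B=\left\lceil2\kappa\,(j\Lambda/\theta)^2\right\rceil.\]

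\begin{lemma}\label{lem:sampling}
Every augmentation of $G^x$ with size at most $Km$ and thickness at most $t$ has hop count greater than $D/2$.
\end{lemma}

\begin{proof}
Suppose that $E_+$ is a counterexample, and cut the critical paths by Lemma~\ref{lem:pieces}. We will find a subset of $E_+$ that violates Lemma~\ref{lem:lift}.

\medskip\noindent\emph{Choosing a level.}
Each critical path has fewer than $D/2$ cuts. So at least $D/2$ of its steps lie wholly within a piece. The whole steps of a piece form an interval. If this interval is nonempty, call its step $i$ of maximum level the \emph{top step}. By Claim~\ref{claim:ruler}, the piece has fewer than $2\ell_i$ whole steps.

There are $h+1$ levels. Hence for some level $\ell$, there are at least $PD/(4(h+1)\ell)$ pairs consisting of a critical path and one of its pieces with a top step of level $\ell$. Call all such pairs \emph{items}. Put $\Delta=B^{j-1}D/\ell$, and write the number of items as $R\Delta$. By \eqref{eq:kappa},
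\[m\le\kappa R\qquad\text{and}\qquad|E_+|\le\kappa R.\]

For an item $I$, let $Y(I)$ be the set of $j$ guess edges in its top step. Let $S(I)\subseteq E_+$ be a set of at most $t$ edges spanning its piece. By Theorem~\ref{thm:Galt}, a guess edge belongs to $Y(I)$ for at most $\Delta$ items. Two distinct guess edges both belong to $Y(I)$ for at most $\Delta/B$ items.

\medskip\noindent\emph{Covering gives rank.}
Say that $H\subseteq E_+$ \emph{covers} a guess edge $e$ if some item $I$ has $e\in Y(I)$ and $S(I)\subseteq H$. We claim that
\begin{equation}\label{eq:cover}
\rank(H)\ge\frac1j\cdot\#\{\text{guess edges covered by }H\}.
\end{equation}
An item with top step $i$ meets only steps in $[i-\ell,i+\ell]$, including the partial steps at its ends. By Claim~\ref{claim:ruler}, only step $i$ among these has level $\ell$. Restrict all incidence vectors to the guess edges in steps of level $\ell$. The vector of an item $I$ then has support exactly $Y(I)$. Choose a basis from the restricted vectors of the items with $S(I)\subseteq H$. Every covered edge is in the support of a basis vector, and each support has size $j$. This proves \eqref{eq:cover}.

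\medskip\noindent\emph{Assigning items to guess edges.}
Call $f\in E_+$ \emph{heavy} if $f\in S(I)$ for more than $\Lambda\Delta$ items, and \emph{light} otherwise. There are at most $tR/\Lambda$ heavy edges. A light edge $f$ is \emph{tied} to a guess edge $e$ if at least $\theta\Delta$ items have both $f\in S(I)$ and $e\in Y(I)$. Each light edge is tied to at most $j\Lambda/\theta$ guess edges.

Discard an item $I$ if some light edge of $S(I)$ is tied to two edges of $Y(I)$. By the choice of $B$, the number of discarded items is at most
\[\kappa R\cdot(j\Lambda/\theta)^2\cdot\Delta/B\le R\Delta/2.\]
For a remaining item, $|S(I)|\le t<j=|Y(I)|$. So some $e\in Y(I)$ is tied to no light edge of $S(I)$. Assign $I$ to one such $e$.

Call a guess edge \emph{rich} if at least $\Delta/(4\kappa)$ items are assigned to it. There are at most $\kappa R$ guess edges, so those that are not rich receive at most $R\Delta/4$ items. The rich edges receive at least $R\Delta/4$ items, and each receives at most $\Delta$. Thus there are at least $R/4$ rich edges.

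\medskip\noindent\emph{Sampling.}
Let $H$ contain all heavy edges, and each light edge independently with probability $q$. Fix a rich edge $e$. If an item assigned to $e$ has no light edge, then $H$ always covers $e$.

Otherwise, each item assigned to $e$ shares a light edge with at most $t\theta\Delta$ items assigned to $e$, counting itself. This is because none of its light edges is tied to $e$. We can therefore greedily choose at least
\[\frac{\Delta/(4\kappa)}{t\theta\Delta}=q^{-t}\]
of these items with pairwise disjoint sets of light edges. For the chosen items, the events $S(I)\subseteq H$ are independent, and each has probability at least $q^t$. So $e$ is covered with probability at least $1-(1-q^t)^{q^{-t}}\ge1/2$.

By \eqref{eq:cover}, $\mathbb{E}[\rank(H)]\ge R/(8j)$. On the other hand, Lemma~\ref{lem:lift} applies to every outcome of $H$, and gives
\[\mathbb{E}[\rank(H)]\le L\,\mathbb{E}|H|\le L\left(\frac{tR}{\Lambda}+q\kappa R\right)=\frac{R}{10j}.\]
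This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Om}]
Our parameters satisfy $B=(2^tK\log n)^{O(t)}$, and so $Q=B^j=(2^tK\log n)^{O(t^2)}$. Before padding, the lift has at most $2^{O(j)}Q^3D^4h^3$ vertices in the reachability version, and at most $2^{O(j)}QD^2h^2$ in the weighted version.

Take the largest $h\ge2$ for which the relevant bound is at most $n$. Then $D/2\ge n^{1/4}/Z$ in the first case and $D/2\ge n^{1/2}/Z$ in the second, for some $Z=(2^tK\log n)^{O(t^2)}$. Lemma~\ref{lem:sampling} gives the result. If no such $h$ exists, the claimed bound is at most $1$ for a suitable $Z$ of this form, and a graph with one edge suffices.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

When size is measured against $n$, Steiner vertices change the worst-case hopbound of exact hopsets by at most a polylogarithmic factor at every size $p\ge n$. They also do not circumvent the $n^{1/4}$ lower bound for near-linear shortcut sets. We do not know whether $1/4$ is the right exponent, with or without Steiner vertices.

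\paragraph{Limitations of the Lifting Argument.}
A lift has only $O(m)$ random bits, and an augmentation with $m$ edges can record all of them. Section~\ref{sec:Om} gets around this by sampling, but a bypass with $t$ light edges survives with probability only $q^t$. This is the reason for the thickness restriction. The question of \cite{BFH26}, whether $m^{1+o(1)}$ edges of unrestricted thickness always give diameter $o(n^{2/9})$, therefore remains open. Theorems~\ref{thm:shortcut} and~\ref{thm:Om} show that a construction achieving this would need $\Omega(m/\log^2n)$ edges on some graphs, and unbounded thickness.

\end{document}
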